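\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[plainpages=false]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title{The slowest volume growth of a complete hyperk\"ahler manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a complete non-compact irreducible hyperk\"ahler manifold of real dimension $4n$ has volume growth at least $r^n$. Nothing is assumed about its curvature or its end. The exponent is optimal: for every $n$, a crepant resolution of $(\C^*\times E)^n/S_{n+1}$, where $E$ is an elliptic curve, carries a complete metric with holonomy $Sp(n)$ and volume growth $r^n$.

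Consequently, holonomy $Sp(n)$ is compatible with linear volume growth only when $n=1$. A non-constant holomorphic function of polynomial growth raises the exponent to $2n$, which is again optimal. We also show that compact subvarieties have complex dimension at most $n$, and that the curvature is not square integrable when $n\geq2$.

The proofs start from an observation in Y. Wang's work on ALG metrics: over a one-dimensional base, the complex Hessian of a fiber average is a Laplacian. On a hyperk\"ahler manifold a version of this holds in every dimension.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}

By a theorem of Calabi and Yau \cite{Yau76}, a complete non-compact Ricci flat manifold has at least linear volume growth. Linear growth occurs with holonomy $SU(n)$ \cite{TY,HHN}, $G_2$ \cite{KN} and $Spin(7)$ \cite{Kovalev}. The remaining special Ricci flat holonomy is $Sp(n)$. When $n=1$ there are the ALH gravitational instantons \cite{BM,Hein}. When $n\geq2$, Haskins-Hein-Nordstr\"om \cite[Theorem B]{HHN} rule out ends that converge exponentially to a cylinder. They also ask what the Calabi-Yau condition implies about linear volume growth in general. Such growth does not force a smooth cylindrical end, as the examples of Liang \cite{Liang} show.

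This leaves the question of how slowly a complete manifold with holonomy $Sp(n)$ can grow. To our knowledge, no general bound better than the linear one was available. We determine the exact exponent for every $n$.

\begin{Def}\label{def type}
Let $M$ be a complete non-compact hyperk\"ahler manifold of real dimension $4n$. We call $M$ \emph{irreducible} if its holonomy representation is irreducible. We say $M$ is of \emph{non-compact type} if it is irreducible, or if it is simply connected and has no compact de Rham factor. Fix $p\in M$. Let $B(r)$ be the ball of radius $r$ about $p$, and $V(r)$ its volume.
\end{Def}

\begin{thm}\label{thm main}
Let $n\geq1$.
\begin{enumerate}
\item If $M^{4n}$ is of non-compact type, there is $c>0$ such that $V(r)\geq cr^n$ for all $r\geq1$.
\item There is a complete simply connected $4n$-manifold with holonomy $Sp(n)$ such that $V(r)\leq Cr^n$ for all $r\geq1$.
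\end{enumerate}
\end{thm}

\begin{rmk}
The constant $c$ depends on $M$ and $p$. Compact factors have to be excluded, since the product of an ALH space with $K3$ surfaces grows linearly.
\end{rmk}

Holomorphic functions of moderate growth force faster volume growth.

\begin{thm}\label{thm hol}
Suppose $M^{4n}$ is irreducible, and that for one of its complex structures it has a non-constant holomorphic function of polynomial growth. Then
$$V(r)\geq c\,r^{2n}(\log r)^{-n}\quad\text{for } r\geq2.$$
For every $n$ there is such an $M$ with holonomy $Sp(n)$ and $V(r)\leq Cr^{2n}$.
\end{thm}

We do not know whether the logarithm can be removed. The same method restricts subvarieties and curvature.

\begin{cor}\label{cor sub}
Let $M^{4n}$ be of non-compact type.
\begin{enumerate}
\item For each of its complex structures, every compact analytic subvariety has complex dimension at most $n$. There is no compact hyperk\"ahler submanifold of positive dimension.
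\item Let $F\not\equiv0$ be the curvature of a metric connection on a vector bundle, and suppose $F$ has type $(1,1)$ for $I$, $J$ and $K$. Then $\int_{B(r)}|F|^2\geq cr^{n-1}$ for large $r$. This applies to the Riemann curvature of $M$ unless $M$ is flat.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor linear}
A complete non-compact simply connected hyperk\"ahler manifold with $\liminf r^{-2}V(r)=0$ is the product of a compact manifold and a $4$-manifold.
\end{cor}

Corollary \ref{cor linear} extends the theorem of \cite{HHN} to manifolds with no asymptotic model. Corollary \ref{cor sub}(1) is a non-compact counterpart of Matsushita's bound on the dimension of fibers \cite{Matsushita}. It shows that the generalized ALG manifolds of Wang \cite{Wang}, whose ends contain compact divisors, are never irreducible hyperk\"ahler in complex dimension greater than $2$.

The closest result we know in K\"ahler geometry is due to Chen-Zhu \cite{CZ}. They prove that positive bisectional curvature forces the volume to grow at least like $r^{\dim_\C}$, by integrating a Monge-Amp\`ere measure by parts. We follow that plan. Hyperk\"ahler curvature has no sign, so the source of positivity has to be different.

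\subsection{Quaternionic plurisubharmonic potentials}

A function is \emph{quaternionic plurisubharmonic} (qpsh) if the trace of its Hessian over every quaternionic line is non-negative. It is \emph{strictly} qpsh if these traces are positive. The notion is due to Alesker \cite{Alesker} and Alesker-Verbitsky \cite{AV}.

\begin{prop}\label{prop potential}
\begin{enumerate}
\item If $M$ is of non-compact type, it has a smooth strictly qpsh function with bounded gradient.
\item Let $\psi(r)$ be $1$, $\log(2+r)$, or $(1+r)^a$ with $a>0$. Suppose $M$ is irreducible and has a smooth non-constant qpsh function $w\leq C\psi(d(p,\cdot))$. Then it has a smooth strictly qpsh function $v$ with $0\leq v\leq C'\psi(d(p,\cdot))$.
\end{enumerate}
\end{prop}

This is an analogue of results of Ni-Tam \cite{NT} for non-negative bisectional curvature. The proof of (1) is modelled on the matrix Harnack inequality of Cao-Ni \cite{CN}.

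\subsection{Representative examples}
\subsubsection{Growth $r^n$}
Let $E$ be an elliptic curve. In the Hilbert scheme of $n+1$ points on $\C^*\times E$, take the subschemes whose points add up to the identity. This non-compact generalized Kummer variety is the example in Theorem \ref{thm main}(2). For $n=1$ it is the manifold underlying the ALH Kummer construction of Biquard-Minerbe \cite{BM}.

\subsubsection{Growth $r^{2n}$}
Replacing $\C^*$ by $\C$ gives the example in Theorem \ref{thm hol}. These varieties are closely related to moduli spaces of parabolic Higgs bundles \cite{Groechenig}, and we do not claim that the existence of a metric on them is new. One construction treats both families.

\subsubsection{Sharpness of Corollary \ref{cor sub}}
Both families contain compact complex tori of dimension $n$. On a product of $n$ ALH spaces, $\int_{B(r)}|Rm|^2$ is comparable to $r^{n-1}$.

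\subsection{Sketch of the proof}

On a product $\C\times Y$, Wang \cite[Section 3.2]{Wang} splits a K\"ahler potential as $\phi=\underline\phi+\phi_0$, where $\underline\phi$ is the average over $Y$. The remainder $\phi_0$ is controlled through the fiber. The average is controlled because $\ddb\underline\phi$ is just its Laplacian, which the Monge-Amp\`ere equation expresses as a quadratic term. This last step needs a base of dimension one.

On a hyperk\"ahler Lagrangian fibration of any dimension, the step survives (Lemma \ref{lem average}). The complex Hessian of a fiber average is, in each direction, the fiber average of the Laplacian along one quaternionic line. This singles out an operator $\cH$, the Hessian averaged over the quaternions, which makes sense without a fibration.

\medskip
Step 1: the lower bounds. Like Wang's average, $\cH$ commutes with the Laplacian, with no curvature term. If $\Delta\varphi=\varphi>0$, the maximum principle then gives $\cH\log\varphi\geq0$, and irreducibility makes the inequality strict. We integrate the determinant of $\cH\log\varphi$ by parts $n$ times. Each integration gains a factor $r^{-1}$.

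\medskip
Step 2: the examples. These are limits of compact generalized Kummer varieties. We split the potential as Wang does. The average is plurisubharmonic because its Hessian is a non-negative quadratic term, and the remainder is bounded on each fiber. Together these give estimates that do not depend on the size of the base.

\medskip
Organization: Section \ref{sec setup} fixes notation. Section \ref{sec growth} bounds the volume assuming a potential. Section \ref{sec commute} contains the commutation formulas, and Section \ref{sec potential} constructs the potential and proves the lower bounds. Section \ref{sec fiber} treats fiber averages, and Section \ref{sec examples} constructs the examples. Three standard lemmas are proved in the Appendix.

\section{Setup}\label{sec setup}
\subsection{For the main theorem}

Write $I_0,\dots,I_3$ for $1,I,J,K$, where $IJ=K$. Put
$$\omega=g(I\cdot,\cdot),\qquad \Omega=g(J\cdot,\cdot)+i\,g(K\cdot,\cdot).$$
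Types of forms refer to $I$. We identify symmetric $2$-tensors with endomorphisms, and call them \emph{Hermitian} if they commute with $I,J,K$. For a symmetric tensor $h$ and a function $u$, define the Hermitian tensors
$$h^{\HH}=\sum_{a=0}^3h(I_a\cdot,I_a\cdot),\qquad \cH u=(\nabla^2u)^{\HH}.$$
Thus $u$ is qpsh when $\cH u\geq0$. We have $\tr\cH u=4\Delta u$ and
\begin{equation}\label{eq levi}
\tfrac12\cH u(\xi,\xi)=\ddb u(\xi,I\xi)+\ddb u(J\xi,IJ\xi).
\end{equation}
So plurisubharmonic (psh) functions are qpsh, and pluriharmonic functions satisfy $\cH u=0$. A convex increasing function of a qpsh function is qpsh.

\subsection{For the Monge-Amp\`ere operator}

A Hermitian tensor $h$ defines a $(2,0)$-form $\Omega_h=\Omega(h\cdot,\cdot)$. We call $h$ \emph{closed} if $\partial\Omega_h=0$. Define a symmetric multilinear function $D$ by
$$\Omega_{h_1}\wedge\dots\wedge\Omega_{h_n}=D(h_1,\dots,h_n)\,\Omega^n.$$
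The following facts are standard \cite{Alesker,AV}.

\begin{lem}\label{lem algebra}
\begin{enumerate}
\item $D$ is real, and $D(h_1,\dots,h_n)\geq0$ when all $h_j\geq0$. Moreover $D(h,g,\dots,g)=\tr h/4n$.
\item Let $\xi$ be a vector field and $S$ the symmetric part of $\nabla\xi$. Then
$$\partial(\iota_\xi\Omega)=\tfrac12\Omega_{S^{\HH}}+i\,\Omega_{h'}$$
for a Hermitian tensor $h'$, which vanishes if $\xi$ is a gradient. In particular $\cH u$ is closed.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At a point, $h$ acts by scalars $\lambda_j$ on $n$ orthogonal quaternionic lines. Then $\Omega_h=\sum\lambda_j\Omega_j$, where $\Omega_j$ is the part of $\Omega$ on the $j$-th line and $\Omega_j^2=0$. Hence $D(h,\dots,h)=\prod\lambda_j$, which gives reality and the trace formula.

For positivity we may assume, by linearity, that each $h_j$ is supported on one line. Then $\Omega_{h_j}^2=0$, so $n!\,D(h_1,\dots,h_n)=D(h,\dots,h)\geq0$ with $h=\sum h_j$.

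(2) With $N=\nabla\xi$ we have $d\iota_\xi\Omega=\Omega(N\cdot,\cdot)+\Omega(\cdot,N\cdot)$. The part of $N$ that anticommutes with $I$ contributes a $(1,1)$-form. The rest is $N_0+IN_1$, where $N_0$ and $N_1$ commute with $I,J,K$. It contributes $\Omega_{N_0+N_0^T}+i\,\Omega_{N_1+N_1^T}$. Here $N_0+N_0^T=\frac12S^{\HH}$, and $N_1$ is skew if $N$ is symmetric.
\end{proof}

\subsection{Other terms and conventions}

Manifolds are connected. On tensors, $\Delta=\tr\nabla^2$. We write $\Box=\tr_\omega\ddb=\frac12\Delta$ on functions. The notation $h^{[k]}$ means that the argument $h$ is repeated $k$ times. Constants $c,C$ are positive and may change from line to line. They never depend on $r$, and in Section \ref{sec examples} they do not depend on the parameter $L$ unless written $C_L$.

\section{Volume growth assuming a potential}\label{sec growth}

The following is a quaternionic Chern-Levine-Nirenberg inequality, arranged so that only Lipschitz cutoff functions are needed.

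\begin{prop}\label{prop mass}
Let $v$ be a smooth strictly qpsh function on a complete hyperk\"ahler manifold $M^{4n}$, and put $\Lambda(r)=\osc_{B(r)}v$. Let $e\geq0$ be a closed Hermitian tensor that is not identically zero. Then, for large $r$,
$$\int_{B(r)}\tr e\geq c\left(\frac{r^2}{\Lambda(r)}\right)^{n-1},\qquad V(r)\geq c\left(\frac{r^2}{\Lambda(r)}\right)^{n}.$$
\end{prop}

\begin{proof}
Add a constant so that $0\leq v\leq\Lambda=\Lambda(r)$ on $B(r)$.

Step 1. Let $T\geq0$ be a divergence-free symmetric tensor with $\langle T,\nabla^2v\rangle\geq0$. Let $\chi$ be Lipschitz with compact support in $B(r)$. Multiply $\dv(T\nabla v)\geq0$ by $\chi^2v$ and integrate. The Cauchy-Schwarz inequality gives
$$\int\chi^2T(\nabla v,\nabla v)\leq4\Lambda^2\int T(\nabla\chi,\nabla\chi).$$
Therefore
\begin{equation}\label{eq cacc}
\int\chi^2\langle T,\nabla^2v\rangle=-2\int\chi\,T(\nabla\chi,\nabla v)\leq4\Lambda\int T(\nabla\chi,\nabla\chi).
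\end{equation}

Step 2. Put $\mu_k=D(e,(\cH v)^{[k]},g^{[n-1-k]})\geq0$. For $1\leq k\leq n-1$ define a symmetric tensor $T_k$ by
$$\langle T_k,h\rangle=D(h^{\HH},e,(\cH v)^{[k-1]},g^{[n-1-k]}).$$
Then $\langle T_k,\nabla^2v\rangle=\mu_k$. Since $0\leq(\xi\otimes\xi)^{\HH}\leq|\xi|^2g$, Lemma \ref{lem algebra}(1) gives $0\leq T_k\leq\mu_{k-1}g$.

For a compactly supported vector field $\xi$, apply Stokes' theorem to the $(2n-1,2n)$-form
$$\iota_\xi\Omega\wedge\Omega_e\wedge\Omega_{\cH v}^{k-1}\wedge\Omega^{n-1-k}\wedge\overline\Omega^n.$$
All factors except the first are $\partial$-closed. By Lemma \ref{lem algebra}(2), the real part of the result is $\int\langle T_k,\nabla\xi\rangle=0$. So $T_k$ is divergence-free.

Step 3. Apply \eqref{eq cacc} to $T_{n-1},\dots,T_1$, with cutoff functions on nested balls between $B(r/2)$ and $B(r)$. This gives
$$\int_{B(r/2)}\mu_{n-1}\leq C(\Lambda r^{-2})^{n-1}\int_{B(r)}\tr e.$$
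Since $\cH v>0$, we have $\mu_{n-1}>0$ wherever $e\neq0$. So the left side is bounded below for large $r$, which proves the first inequality.

For the second, use the first with $e=\cH v$ on $B(r/2)$. Then note that \eqref{eq cacc} with $T=g$ gives $\int_{B(r/2)}\Delta v\leq C\Lambda r^{-2}V(r)$.
\end{proof}

\section{The averaged Hessian commutes with the Laplacian}\label{sec commute}

The curvature cancellation below is well known. A cancellation of the same kind is used by Dinew-Sroka \cite{DS} on compact hyperk\"ahler manifolds.

\begin{lem}\label{lem commute}
On a hyperk\"ahler manifold, for all vectors $\xi,\eta,\zeta$ and smooth functions $u$,
\begin{align}
&\sum_aR(I_a\xi,\eta,\zeta,I_a\xi)=0,\label{eq curv}\\
&\Delta\cH u=\cH\Delta u,\label{eq comm}\\
&\cH|\nabla u|^2(\xi,\xi)=2\sum_a|\nabla^2u(I_a\xi,\cdot)|^2+2(\nabla_{\nabla u}\cH u)(\xi,\xi).\label{eq bochner}
\end{align}
\end{lem}

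\begin{proof}
On a K\"ahler manifold the Bianchi identity gives
$$R(\xi,\eta,\eta,\xi)+R(I\xi,\eta,\eta,I\xi)=R(\xi,I\xi,I\eta,\eta).$$
Replace $\xi$ by $J\xi$. The right side changes sign, because $IJ=-JI$ and $R$ is $J$-invariant in its first two arguments. Adding the two identities and polarizing in $\eta$ proves \eqref{eq curv}.

Since $Ric=0$, the difference $(\Delta\nabla^2u-\nabla^2\Delta u)(\xi,\xi)$ is a constant multiple of $\sum_{j,k}R(\xi,e_j,e_k,\xi)\nabla^2u(e_j,e_k)$. Also,
$$\nabla^2|\nabla u|^2(\xi,\xi)=2|\nabla^2u(\xi,\cdot)|^2+2(\nabla_{\nabla u}\nabla^2u)(\xi,\xi)+2R(\xi,\nabla u,\nabla u,\xi).$$
Sum both formulas over the four vectors $I_a\xi$. The curvature terms vanish by \eqref{eq curv}, and $I,J,K$ are parallel.
\end{proof}

\section{The potential, and proof of the lower bounds}\label{sec potential}
\subsection{A potential with bounded gradient}

\begin{proof}[Proof of Proposition \ref{prop potential}(1)]
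Suppose first that $M$ is irreducible.

Step 1: the function. Solve $\Delta\varphi_j=\varphi_j$ with boundary value $1$ on an exhaustion of $M$ by smooth domains, and divide by $\varphi_j(p)$. By the Harnack inequality, a subsequence converges to an entire solution $\varphi>0$. Put $u=\log\varphi$, so that
\begin{equation}\label{eq u}
\Delta u+|\nabla u|^2=1.
\end{equation}
The Li-Yau inequality \cite{LY} for the positive heat solution $e^t\varphi$ reads $|\nabla u|^2-1\leq2n/t$. Hence $|\nabla u|\leq1$.

Let $h=\cH u$ and $\mathcal{L}=\Delta+2\nabla_{\nabla u}$. Apply $\cH$ to \eqref{eq u} and use Lemma \ref{lem commute}. For unit $\xi$ we obtain
\begin{equation}\label{eq Lh}
(\mathcal{L}h)(\xi,\xi)=-2\sum_a|\nabla^2u(I_a\xi,\cdot)|^2\leq-\tfrac12h(\xi,\xi)^2.
\end{equation}

Step 2: $h\geq0$. Let $\lambda$ be the least eigenvalue of $h$, and suppose $\lambda(x_0)<0$. For $R\geq1$ put $\chi=(1-d(x_0,\cdot)^2/R^2)^2$. On the ball of radius $R$ about $x_0$, the function $-\chi\lambda$ has a positive interior maximum, say at $x_1$. By Calabi's argument \cite{Calabi} we may assume that $\chi$ is smooth there. Laplacian comparison and $|\nabla u|\leq1$ give $\mathcal{L}\chi\geq-C/R$. Also $|\nabla\chi|^2\leq C\chi/R^2$.

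Extend a unit eigenvector $\xi$ for $\lambda(x_1)$ by radial parallel transport, and put $w=-h(\xi,\xi)$. Then $\chi w$ has a local maximum at $x_1$, where $\nabla\xi=0$ and $\Delta\xi=0$. By \eqref{eq Lh}, at that point
$$0\geq\mathcal{L}(\chi w)\geq\tfrac12\chi w^2+w\,\mathcal{L}\chi-2w\frac{|\nabla\chi|^2}{\chi}.$$
So $-\lambda(x_0)\leq(\chi w)(x_1)\leq C/R$. Letting $R\to\infty$ gives a contradiction.

Step 3: $h>0$. By \eqref{eq Lh} and Lemma \ref{lem strong}, the kernel of $h$ is a parallel subbundle. So either $h>0$ or $h\equiv0$. In the second case \eqref{eq Lh} gives $\nabla^2u=0$, and then \eqref{eq u} gives $|\nabla u|=1$. A non-zero parallel vector field contradicts irreducibility.

Finally, suppose $M$ is simply connected with no compact factor. It is then a product of some $\HH^k$ and of non-compact irreducible hyperk\"ahler manifolds. Take the sum of the functions just constructed and of $\sqrt{1+|x|^2}$ on $\HH^k$.
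\end{proof}

\subsection{Making a qpsh function strict}

\begin{proof}[Proof of Proposition \ref{prop potential}(2)]
Replace $w$ by $\log(1+e^w)$. Then $w\geq0$, the growth bound persists, and $\cH w\geq0$ is non-zero wherever $dw\neq0$. Let $P_t$ be the heat semigroup, and put
$$v=\int_0^\infty e^{-t}P_tw\,dt,\qquad\text{so that}\quad v-\Delta v=w.$$
We have $\psi(d(p,y))\leq C\psi(d(p,x))(1+d(x,y))^N$ for some $N$. By the Gaussian bound \cite{LY}, the $N$-th moment of the heat kernel is $O(t^{N/2})$. Hence $0\leq v\leq C\psi(d(p,\cdot))$.

By \eqref{eq comm}, the tensor $h=\cH v$ satisfies
\begin{equation}\label{eq resolvent}
\Delta h-h=-\cH w\leq0.
\end{equation}
Let $\nu\geq0$ be the negative part of the least eigenvalue of $h$. It is locally Lipschitz. Testing \eqref{eq resolvent} on radially parallel eigenvectors shows $\Delta\nu\geq\nu$ in the barrier sense, hence weakly. Thus $\int\chi^2\nu^2\leq\int|\nabla\chi|^2\nu^2$ for every cutoff function $\chi$, and so
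$$\int_{B(r)}\nu^2\leq r^{-2}\int_{B(2r)}\nu^2.$$
Unless $\nu\equiv0$, this integral grows faster than every power of $r$.

On the other hand, $v$ and $\Delta v$ grow polynomially. By integration by parts, so does $\int_{B(r)}|\nabla v|^2$. So does $\int_{B(r)}|\nabla^2v|^2$, because $Ric=0$ gives
$$|\nabla^2v|^2=(\Delta v)^2+\dv\big(\nabla^2v\,\nabla v-\Delta v\,\nabla v\big).$$
Since $\nu\leq4|\nabla^2v|$, we conclude that $h\geq0$. By \eqref{eq resolvent}, $h\not\equiv0$. Lemma \ref{lem strong} and irreducibility now give $h>0$.
\end{proof}

\subsection{Finishing the proof of the lower bounds}

\begin{proof}[Proof of Theorem \ref{thm main}(1), Corollary \ref{cor linear} and the lower bound in Theorem \ref{thm hol}]
The function from Proposition \ref{prop potential}(1) has $\Lambda(r)\leq Cr$. So Proposition \ref{prop mass} gives $V(r)\geq cr^n$. For Corollary \ref{cor linear}, split off the compact de Rham factors and apply this bound to what remains.

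If $s$ is a non-constant holomorphic function of polynomial growth, then $w=\log(1+|s|^2)$ is non-constant and qpsh, with logarithmic growth. Proposition \ref{prop potential}(2) gives a strictly qpsh function with $\Lambda(r)\leq C\log r$. Apply Proposition \ref{prop mass} again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor sub}]
Let $u$ be strictly qpsh.

(1) Suppose $\ddb u\leq0$ on a complex subspace $N$ of a tangent space. Then $N\cap JN=0$ by \eqref{eq levi}, so $\dim_\C N\leq n$. Hence $\ddb u$ has at least $n$ positive eigenvalues at every point.

Let $Z$ be a compact irreducible subvariety of dimension greater than $n$, and let $u|_Z$ attain its maximum at $x$. Choose an $n$-dimensional local complex submanifold through $x$ on which $u$ is strictly psh. It meets $Z$ in a set of positive dimension at $x$. This contradicts the maximum principle.

A hyperk\"ahler submanifold is totally geodesic with quaternionic tangent spaces. So $u$ is strictly subharmonic on it, and it cannot be compact unless it is a point.

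(2) Put $e(\xi,\eta)=\langle\iota_\xi F,\iota_\eta F\rangle$. This tensor is Hermitian and non-negative, and its trace is a multiple of $|F|^2$. By Proposition \ref{prop mass}, it suffices to show that $e$ is closed.

At a point, each component $\alpha$ of $F$ in an orthonormal basis of the structure Lie algebra lies in $\mathfrak{sp}(n)$. So $\alpha=\sum a_j\alpha_j$, where the $\alpha_j$ are anti-self-dual K\"ahler forms on orthogonal quaternionic lines. We have $\alpha_j\wedge\overline\Omega_j=0$ and $\alpha_j^2=-\frac12\Omega_j\wedge\overline\Omega_j$. Therefore
$$\alpha^2\wedge\overline\Omega^{n-1}=-\frac1{2n}\Big(\sum a_j^2\Omega_j\Big)\wedge\overline\Omega^n.$$
Summing over the components, $\Omega_e\wedge\overline\Omega^n$ is a constant multiple of the closed form $\tr(F\wedge F)\wedge\overline\Omega^{n-1}$. Hence $\partial\Omega_e=0$.
\end{proof}

\section{Fiber averages on Lagrangian fibrations}\label{sec fiber}

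In this section $f$ is a proper holomorphic submersion from a hyperk\"ahler $4n$-manifold, not necessarily complete. Its fibers $Y_b$ are connected and Lagrangian for $\Omega$. Then $J$ exchanges $TY_b$ with its orthogonal complement. For a tangent vector $\xi$ of the base, let $\xi^h$ be its lift orthogonal to the fiber.

When $n=1$ and the metric is a product, \eqref{eq average} below is the identity used in \cite{Wang}.

\begin{lem}\label{lem average}
\begin{enumerate}
\item For every smooth function $w$,
\begin{equation}\label{eq average}
\ddb\Big(\int_{Y_b}w\,\omega^n\Big)(\xi,I\xi)=\frac12\int_{Y_b}\cH w(\xi^h,\xi^h)\,\omega^n.
\end{equation}
\item The form $f_*\omega^{n+1}$ depends only on $\Omega$ and on the classes $[\omega|_{Y_b}]$.
\item If $w$ is qpsh, then $b\mapsto\max_{Y_b}w$ is psh.
\end{enumerate}
\end{lem}

\begin{proof}
The form $\vartheta=\iota_{\xi^h}\Omega|_{Y_b}$ does not depend on the lift. It is holomorphic, hence closed. Away from $\xi=0$, choose a unitary frame $e_1,\dots,e_n$ of $TY_b$ with $e_1$ proportional to $J\xi^h$. Then $\frac i2\vartheta\wedge\overline\vartheta=|\xi^h|^2\,e_1^\flat\wedge(Ie_1)^\flat$.

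Put $\rho=\ddb w$ and $\rho_j=\rho(e_j,Ie_j)$. The left side of \eqref{eq average} equals
$$f_*(\rho\wedge\omega^n)(\xi,I\xi)=\int_{Y_b}\Big(\rho(\xi^h,I\xi^h)+|\xi^h|^2\sum_j\rho_j\Big)\omega^n.$$
The terms with $j\geq2$ add up to $n(n-1)\frac i2\vartheta\wedge\overline\vartheta\wedge\rho\wedge\omega^{n-2}$, which is exact. The term with $j=1$ is $\rho(J\xi^h,IJ\xi^h)\,\omega^n$. Now \eqref{eq levi} gives (1). In the same way,
$$f_*\omega^{n+1}(\xi,I\xi)=(n+1)\int_{Y_b}|\xi^h|^2\omega^n=n(n+1)\int_{Y_b}\tfrac i2\vartheta\wedge\overline\vartheta\wedge\omega^{n-1},$$
which gives (2).

For (3), let $k>0$ and let $\theta$ be a local pluriharmonic function on the base. Then $e^{kw+\theta}$ is qpsh, so $e^\theta\int_{Y_b}e^{kw}\omega^n$ is psh by (1). Since $\theta$ is arbitrary, $\log\int_{Y_b}e^{kw}\omega^n$ is psh. Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{lem}\label{lem two}
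Let $g'$ be another hyperk\"ahler metric with the same $I$ and $\Omega$, and suppose $\omega'=\omega+\ddb v$. Write $g'=g(A\cdot,\cdot)$.
\begin{enumerate}
\item We have $J^{-1}AJ=A^{-1}$ and $\cH v=2(A+A^{-1}-2)\geq0$.
\item The function $b\mapsto\osc_{Y_b}v$ is psh.
\item There is a pluriharmonic function $\theta$ on the base with $\min_{Y_b}v\leq\theta(b)\leq\max_{Y_b}v$.
\end{enumerate}
\end{lem}

\begin{proof}
Equality of the forms $\Omega$ gives $J'=A^{-1}J$. Then $J'^2=-1$ gives $J^{-1}AJ=A^{-1}$, and \eqref{eq levi} gives the formula for $\cH v$. By symmetry $-v$ is qpsh for $g'$, so (2) follows from Lemma \ref{lem average}(3).

For (3), let $\theta(b)$ be the mean of $v$ over $Y_b$ for the measure $\sum_{j=0}^n\omega^j\wedge\omega'^{\,n-j}$, whose total mass is constant. Then $\ddb\theta$ is a constant multiple of $f_*(\omega'^{\,n+1}-\omega^{n+1})$. This vanishes by Lemma \ref{lem average}(2).
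\end{proof}

\section{Construction and holonomy of the examples}\label{sec examples}
\subsection{The crepant resolution and its compact approximations}

Let $m=n+1$, and let $E$ be a flat elliptic curve of area $3m$. Let $\Sigma$ be either the cylinder $\C/i\Z$ or the plane $\C$. Put
$$\cB=\Big\{z\in\Sigma^m:\sum z_j=0\Big\},\qquad Y=\Big\{w\in E^m:\sum w_j=0\Big\}.$$
The product $\cB\times Y$ has a flat hyperk\"ahler metric $g_0$. Its forms are $\omega_0=\omega_\cB+\omega_Y$ and $\Omega=\sum dz_j\wedge dw_j$, where
$$\omega_\cB=\tfrac i2\sum dz_j\wedge d\overline z_j=\ddb\sum(\mathrm{Re}\,z_j)^2.$$

Let $X$ be the fiber over $0$ of the summation map $\mathrm{Hilb}^m(\Sigma\times E)\to\Sigma\times E$. It resolves $(\cB\times Y)/S_m$, and $\Omega$ extends to a symplectic form on it \cite{Beauville}. Let $\cE$ be the exceptional divisor. There is a proper map
$$s=(s_1,\dots,s_n):X\to\cB/S_m\cong\C^n.$$
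For the cylinder, $s_k$ is the $k$-th elementary symmetric function of the $e^{2\pi z_j}$. For the plane, it is the $(k+1)$-st elementary symmetric function of the $z_j$.

We call the hypersurfaces $\{z_j=z_k\}$ \emph{walls}, and write $\cB^\circ$ for their complement. The open set $(\cB^\circ\times Y)/S_m$ is dense in $X$. On it we compute upstairs, in $\cB^\circ\times Y$.

For a large integer $L$, replace $\Sigma$ by the torus $\Sigma_L=\C/(L\Z+i\Z)$, respectively $\C/L\Z[i]$. This gives $\cB_L$ and a compact generalized Kummer variety $X_L$. For each $R$ and all large $L$, the set $\{|s|<R\}\subset X$ is also an open subset of $X_L$, with the same $\Omega$.

\begin{lem}\label{lem compact}
For large $L$, the manifold $X_L$ has a hyperk\"ahler metric $g_L$ whose holomorphic symplectic form is $\Omega$. For some number $t_L$ and some function $\Phi_L$, its K\"ahler form satisfies, as currents,
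\begin{equation}\label{eq class}
\omega_L+\tfrac12[\cE]=t_L\,\omega_\cB+\omega_Y+\ddb\Phi_L.
\end{equation}
\end{lem}

\begin{proof}
Let $a_L$ be the area of $\Sigma_L$, and consider the classes $\gamma_t=t[\omega_\cB]+[\omega_Y]-\frac12[\cE]$. A product line bundle of bidegree $(3m,3m)$ on $\Sigma_L\times E$ is the $m$-th power of a very ample bundle, so it is $m$-very ample. By Catanese-G\"ottsche \cite{CG}, the determinant of its tautological bundle on $\mathrm{Hilb}^m$ is very ample. On $X_L$ this says that $\gamma_t$ is K\"ahler for $t=3m/a_L$. As $[\omega_\cB]$ is nef, the same holds for all larger $t$.

The volume of $\gamma_t$ is independent of $L$ at $t=3m/a_L$, and tends to infinity with $t$. The volume of the flat orbifold tends to infinity with $L$. So for large $L$ we can choose $t_L\geq3m/a_L$ that makes the two volumes equal.

Yau's metric \cite{Yau78} in the class $\gamma_{t_L}$ has holonomy $Sp(n)$ \cite{Beauville}. It is therefore hyperk\"ahler with holomorphic form $c\,\Omega$ for some $c>0$. Equality of the volumes forces $c=1$.
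\end{proof}

\subsection{An estimate independent of the size of the base}

On $\cB_L^\circ\times Y$, split $\Phi_L=\underline\Phi+\phi_0$, where $\underline\Phi$ is the average over $Y$ for the flat measure. Locally over the base we have $\omega_L=\omega_0+\ddb v$, with $v=\Phi_L+(t_L-1)\sum(\mathrm{Re}\,z_j)^2$. By Lemma \ref{lem two}(1), $v$ is qpsh for $g_0$. By \eqref{eq average}, its average $\underline v$ is psh. Hence
\begin{equation}\label{eq split}
\omega_L-\ddb\phi_0=\omega_0+\ddb\underline v\geq\omega_\cB.
\end{equation}
Put $\tau=\tr_{\omega_L}\omega_\cB$. Since $J^{-1}AJ=A^{-1}$, and the flat $J$ exchanges the two factors, we also have
\begin{equation}\label{eq tau}
\tau=\tr_{\omega_Y}(\omega_L|_Y).
\end{equation}

We need a barrier along the walls. For every $\delta>0$ there is a compactly supported function $G$ on $\Sigma$ such that $G-\log|z|^2$ is smooth near $0$, while away from $0$ the function $G$ is smooth and $\ddb G\geq-\delta\,\frac i2dz\wedge d\overline z$. Indeed, with $x=\mathrm{Re}\,z$ and $R$ large, take
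$$G=\chi(|x|/R)\big(\log|2\sinh\pi z|^2-Rq(x/R)\big)\quad\text{or}\quad G=\chi(|z|/R)\log|z/R|^2$$
for the cylinder or the plane. Here $\chi$ is a cutoff function equal to $1$ on $[0,1]$, and $q$ is smooth with $q(x)=2\pi|x|$ for $|x|\geq1$.

For large $L$ we regard $G$ as a function on $\Sigma_L$, and set
$$\beta=\sum_{j<k}G(z_j-z_k).$$
This function is bounded above, tends to $-\infty$ at the walls, and satisfies $\ddb\beta\geq-m\delta\,\omega_\cB$ on $\cB_L^\circ$.

\begin{prop}\label{prop estimate}
For a suitable $\delta$ independent of $L$, we have
$$\log\tau+|\phi_0|\leq C(1+|\beta|)\quad\text{on }\cB_L^\circ\times Y.$$
\end{prop}

The test function below is of the type used by Tosatti \cite{Tosatti} for collapsing metrics.

\begin{proof}
Let $\kappa(z)=\log\max_{\{z\}\times Y}\tau$. By \eqref{eq tau}, $\tau$ has mean $n$ on each fiber, so $\kappa\geq0$. All the fibers are the same flat torus. Hence \eqref{eq tau} and Lemma \ref{lem osc} give
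\begin{equation}\label{eq osc}
|\phi_0|\leq C_1(1+\kappa).
\end{equation}
Put $\epsilon=1/(4C_1)$ and $\delta=\epsilon/(4m)$, and consider
$$\Theta=\log\tau-\epsilon\phi_0+2\beta.$$

Near a wall, the symmetric functions of each cluster of nearby $z_j$ are holomorphic on $X_L$. Their differentials bound $\prod_{k}(z_j-z_k)\,dz_j$, where $k\neq j$ runs over the cluster of $j$. So $\kappa\leq C_L-\beta$. By \eqref{eq osc}, $\Theta$ tends to $-\infty$ at the walls. It therefore has a maximum, at some point $(z_0,y_0)$.

The function $\tau$ is a sum of squared norms of holomorphic $1$-forms for a Ricci flat K\"ahler metric, so $\Box\log\tau\geq0$. By \eqref{eq split}, $\Box(-\phi_0)\geq\tau-2n$. At $(z_0,y_0)$ we obtain
$$0\geq\Box\Theta\geq\epsilon(\tau-2n)-\tfrac\epsilon2\tau,\qquad\text{that is,}\quad\tau\leq4n.$$
Compare $\Theta(z_0,y_0)$ with the value of $\Theta$ at a point of the same fiber where $\tau$ is largest. By \eqref{eq osc},
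$$\kappa(z_0)-\tfrac14(1+\kappa(z_0))\leq\log4n+\tfrac14(1+\kappa(z_0)).$$
Thus $\kappa(z_0)\leq C$, and so $\Theta\leq C$ everywhere. Using \eqref{eq osc} once more, $\frac34\kappa\leq C-2\beta$.
\end{proof}

\subsection{The limit and its volume growth}

Step 1: crossing the walls. Fix $\xi\in\C^m$ with distinct entries that sum to zero. For $z\in\cB$, the disk $\{z+\zeta\xi:|\zeta|\leq3\}$ meets the walls in a bounded number of points. So there is a radius $\ell\in[1,2]$ for which the circle
$$\Gamma_z=\{z+\zeta\xi:|\zeta|=\ell\}$$
has distance at least $c_0$ from the walls, with $c_0>0$ independent of $z$. By Proposition \ref{prop estimate}, $\tau$ and $\phi_0$ are uniformly bounded over $\Gamma_z$.

Suppose a function is psh off the walls and locally bounded above. Its restriction to the disk extends to a subharmonic function. So its value at any $z\in\cB^\circ$ is at most its maximum on $\Gamma_z$. We use this three times.

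\medskip
Step 2: gradient bound. The real and imaginary parts of $s_k$ are annihilated by $\cH$. So $|\nabla s_k|^2$ is qpsh by \eqref{eq bochner}. Lemma \ref{lem average}(3) and Step 1 give, on the fiber over $z\in\cB^\circ$ and for large $L$,
\begin{equation}\label{eq grad}
|\nabla s_k|_{g_L}\leq C\max_{\Gamma_z}|ds_k|_{g_0}.
\end{equation}

Step 3: convergence. Fix $R$. Choose $R'$ so large that $\{|s|<R'\}$ contains the disks of Step 1 centered in $\{|s|\leq R\}$. Then choose $L_0$ so that $\{|s|<R'\}\subset X_L$ for all $L\geq L_0$. By \eqref{eq class}, on this set
$$\omega_L=\omega_{L_0}+\ddb v_L,\qquad v_L=\Phi_L-\Phi_{L_0}+(t_L-t_{L_0})\sum(\mathrm{Re}\,z_j)^2.$$
The function $v_L$ is smooth by elliptic regularity. Its oscillation on fibers is psh by Lemma \ref{lem two}(2), and is uniformly bounded over the circles $\Gamma_z$. By Step 1 it is uniformly bounded over $\{|s|\leq R\}$.

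The pluriharmonic function $\theta$ of Lemma \ref{lem two}(3) is locally bounded, so it extends across the image of the walls in $\C^n$. Subtracting it from $v_L$, we may assume $|v_L|\leq C$ on $\{|s|\leq R\}$. By \eqref{eq grad} and Lemma \ref{lem interior}, the metrics $g_L$ are uniformly equivalent to $g_{L_0}$ on $\{|s|\leq R/2\}$. They are bounded in every $C^k$ on smaller sets.

A diagonal subsequence therefore converges smoothly to a hyperk\"ahler metric $g$ on $X$. It has holomorphic form $\Omega$ and satisfies \eqref{eq grad}.

We can also apply Lemmas \ref{lem two}(3) and \ref{lem interior} with $g_0$ in place of $g_{L_0}$. We do so over balls of radius $c_0/2$ centered at distance at least $c_0$ from the walls, using flat coordinates in place of $s$. The hypotheses hold uniformly by Proposition \ref{prop estimate}. In the limit,
\begin{equation}\label{eq equiv}
C^{-1}g_0\leq g\leq Cg_0\quad\text{at distance at least $c_0$ from the walls.}
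\end{equation}

Step 4: completeness and volume. For the cylinder, put $\varrho=\log(2+|s|^2)$. The quantity $1+|s|$ is comparable to $\prod\max(1,|e^{2\pi z_j}|)$. This product bounds $|ds_k|_{g_0}$ up to a constant, and varies by a bounded factor on the disks of Step 1. Hence \eqref{eq grad} gives $|\nabla\varrho|_g\leq C$. Moreover $\varrho$ is comparable to $1+\sum|\mathrm{Re}\,z_j|$.

For the plane, put $N=m!$ and
$$\varrho=\Big(1+\sum_k|s_k|^{2N/(k+1)}\Big)^{1/2N}.$$
This is comparable to $1+|z|$. By \eqref{eq grad}, $|\nabla s_k|_g\leq C\varrho^k$, and again $|\nabla\varrho|_g\leq C$.

In both cases $\varrho$ is proper. So $g$ is complete, and $B(r)\subset\{\varrho\leq Cr\}$ for $r\geq1$. The volume form of $g$ is the flat one, since it is determined by $\Omega$. Therefore $V(r)\leq Cr^n$ for the cylinder, and $V(r)\leq Cr^{2n}$ for the plane. In the second case the $s_k$ have polynomial growth.

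\subsection{Fundamental group and holonomy}

Let $\Delta_{\rm big}\subset\cB\times Y$ be the set where two of the points $(z_j,w_j)$ coincide. It has complex codimension $2$, and $S_m$ acts freely on its complement, with quotient $X\setminus\cE$. Hence
$$\pi_1(X\setminus\cE)=\big(A_n\otimes\pi_1(\Sigma\times E)\big)\rtimes S_m,$$
where $A_n$ is the root lattice. This group is generated by the affine reflections $(\alpha\otimes\gamma,\sigma_\alpha)$, where $\alpha$ is a root, $\sigma_\alpha$ is its transposition, and $\gamma\in\pi_1(\Sigma\times E)$. Each of these is represented by a small loop around $\cE$. As $\pi_1(X\setminus\cE)\to\pi_1(X)$ is onto, $X$ is simply connected.

Let $\Omega'$ be a parallel $(2,0)$-form on $(X,g)$. It is holomorphic, so its pullback extends across $\Delta_{\rm big}$ to $\cB\times Y$. Its coefficients in the flat coframe are constant along $Y$, so they are holomorphic functions on $\cB$. They are bounded on the circles $\Gamma_z$ by \eqref{eq equiv}, hence bounded everywhere by Step 1. Since $\cB$ is $(\C^*)^n$ or $\C^n$, they are constant.

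Thus $\Omega'$ is an $S_m$-invariant $2$-form on two copies of the standard representation. That representation is irreducible and its invariant bilinear form is symmetric. So $\Omega'$ is a multiple of $\Omega$.

It follows that $X$ is not a product of hyperk\"ahler manifolds of positive dimension. It is not flat $\HH$ either, because it contains compact complex tori. By the theorems of de Rham and Berger, its holonomy is $Sp(n)$. This completes the proofs of Theorems \ref{thm main} and \ref{thm hol}. \qed

\section{Appendix}
\subsection{Strong maximum principle for tensors}

The following is the elliptic form of a lemma of Hamilton \cite{Hamilton}.

\begin{lem}\label{lem strong}
Let $h\geq0$ be a smooth symmetric tensor on a connected Riemannian manifold. Suppose $\Delta h+\nabla_\eta h-ah\leq0$ for a smooth vector field $\eta$ and a constant $a\geq0$. Then $\ker h$ is a parallel subbundle.
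\end{lem}

\begin{proof}
Test the inequality on radially parallel eigenvectors. This shows that the sum of the $k$ least eigenvalues of $h$ is a non-negative supersolution in the barrier sense. By \cite{Calabi}, it is either positive everywhere or identically zero. So $\ker h$ has constant rank.

Let $\xi$ be a local section of $\ker h$. Differentiating $h(\xi,\cdot)=0$ gives
$$(\nabla_\eta h)(\xi,\xi)=0,\qquad(\Delta h)(\xi,\xi)=2\sum_jh(\nabla_j\xi,\nabla_j\xi).$$
The hypothesis then forces $\nabla_j\xi\in\ker h$.
\end{proof}

\subsection{Oscillation on a fiber}

\begin{lem}\label{lem osc}
Let $(Y,\omega_Y)$ be a compact K\"ahler manifold of complex dimension $n$. Suppose $\omega_Y+\ddb\phi\geq0$ has trace at most $\Lambda\geq1$. Then $\osc\phi\leq C(1+\log\Lambda)$, where $C$ depends only on $(Y,\omega_Y)$.
\end{lem}

\begin{proof}
Since $|\Delta\phi|\leq C\Lambda$, Green's formula gives $|\nabla\phi|\leq C\Lambda$. So $\phi\leq\min\phi+1$ on a ball of radius $c/\Lambda$. By Tian's inequality \cite{Tian}, $\int_Ye^{\alpha(\max\phi-\phi)}\leq C$ for some $\alpha>0$ depending only on $(Y,\omega_Y)$. Hence $e^{\alpha(\osc\phi-1)}\Lambda^{-2n}\leq C$.
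\end{proof}

\subsection{Interior estimate with a cutoff from the base}

\begin{lem}\label{lem interior}
Let $s$ be a holomorphic map from a K\"ahler manifold $(U,\omega')$ to $\C^n$, with $\{|s|\leq R\}$ compact. Let $\omega=\omega'+\ddb v$ be a Ricci flat K\"ahler form with the same volume form as $\omega'$. Suppose $|v|+|\nabla s|_\omega\leq C_0$ on $\{|s|\leq R\}$. Then $C^{-1}\omega'\leq\omega\leq C\omega'$ on $\{|s|\leq R/2\}$, and $\omega$ is bounded in every $C^k$ on $\{|s|\leq R/4\}$. The bounds depend only on $\omega'$, $s$, $R$, $k$ and $C_0$.
\end{lem}

\begin{proof}
Put $\sigma=\tr_\omega\omega'$ and $\chi=R^2-|s|^2$. The Chern-Lu inequality gives $\Box\log\sigma\geq-C_2\sigma$, where $C_2$ depends on the curvature of $\omega'$. We also have $\Box(-v)=\sigma-\dim_\C U$ and $\Box\log\chi\geq-C\chi^{-2}$. At a maximum of
$$\log\sigma-(C_2+1)v+2\log\chi$$
we therefore find $\chi^2\sigma\leq C$. As $v$ is bounded, $\chi^2\sigma\leq C$ everywhere. Equality of the volume forms gives the two-sided bound. The higher derivatives are bounded by the local estimates of \cite{SW}, applied to a stationary solution.
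\end{proof}

\end{document}
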